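\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Cs}{{$C^*$-al\-ge\-bra}}
\newcommand{\sh}{{$^*$-ho\-mo\-mor\-phism}}

\begin{document}

\title{A simple nuclear \Cs{} of real rank zero\\ with a finite and an infinite projection}
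\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We construct a unital, separable, simple, nuclear \Cs{} in the UCT class which has real rank zero and contains both an infinite projection and a non-zero finite projection. This answers both parts of a question of R\o rdam. It follows that an exchange ring need not be separative, and that the Elliott invariant does not classify simple nuclear \Cs s of real rank zero.

The same method yields a stably finite, simple, nuclear \Cs{} of real rank zero whose $K_0$-group is not weakly unperforated.
\end{abstract}

\section{Introduction}

In a simple von Neumann algebra the non-zero projections are either all finite or all infinite. R\o rdam \cite{Ror} proved that simple \Cs s obey no such rule. His main example \cite[Theorem~6.10]{Ror} is separable and nuclear, belongs to the UCT class, and is neither stably finite nor purely infinite. Its finite projection is detected by Euler classes, following Villadsen \cite{Vil}.

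The \Cs s that most resemble von Neumann algebras in their supply of projections are those of real rank zero \cite{BP}. In the unital case this means that the invertible self-adjoint elements are dense among the self-adjoint ones. R\o rdam asked in \cite[Question~7.6]{Ror} whether a simple \Cs{} with a finite and an infinite projection can (i)~have real rank zero, and (ii)~be nuclear as well. He later showed that his nuclear example does not have real rank zero \cite{Ror05}. The question is Problem~XXIX in \cite{STW}. It was recorded as open in September 2026 in \cite{ABCPV}, along with the question whether every simple \Cs{} of real rank zero has strict comparison.

The known results point towards a dichotomy. A simple unital \Cs{} is stably finite or purely infinite if it is $\mathcal Z$-stable \cite{GJS}, if it is separable of real rank zero and has the corona factorization property \cite{OPR}, or if it comes from a minimal, principal, amenable, ample groupoid \cite{ET}. In the other direction, Ma and Zheng \cite{MZ} recently answered the companion question \cite[Question~7.7]{Ror} with a simple nuclear \Cs{} that is not purely infinite although all its non-zero projections are infinite. Their algebra has a projectionless hereditary subalgebra, so its real rank is not zero.

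We show that the answer to both (i) and (ii) is yes: \emph{there is a unital, separable, simple, nuclear \Cs{} of real rank zero, in the UCT class, which has an infinite unit and a non-zero finite projection} (Theorem~\ref{thm:main}). On the way we obtain a stably finite, simple, nuclear \Cs{} of real rank zero with perforated $K_0$-group (Theorem~\ref{thm:finite}).

The task is to add many projections to a \Cs{} while a given class in $K_0$ remains non-positive. Section~2 shows that this can be done freely, if nuclearity is disregarded. The proof combines the usual linearization trick with a separation argument known in control theory as the S-procedure (cf.\ \cite{MT}). The result is in the spirit of Bergman's universal ring constructions \cite{Ber}.

Section~3 restores nuclearity. The free generators are replaced by operators of bounded rank, and the resulting error is absorbed in copies of a finite dimensional representation. Such representations were used to produce real rank zero by Goodearl \cite{Goo} and Dadarlat \cite{Dad}. That the $K_0$-obstruction survives is proved by applying the Kakutani--Glicksberg fixed point theorem to a state space. This way of obtaining an obstruction is taken from the work of Ravnanger, R\o rdam and Toyota on $K_1$-injectivity \cite{RRT}.

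Section~4 contains the stably finite example. In Sections~5 and~6 the construction is made invariant under a shift, which produces the infinite projection. The use of a shift, and the criterion by which we recognize the finite projection, come from \cite[Section~6]{Ror}.

\section{Adjoining unitaries}

All \Cs s are separable, except for multiplier algebras and $B(H)$. We refer to \cite{Bla} for standard facts. Cuntz comparison is denoted by $\precsim$, and $m\cdot a$ is the direct sum of $m$ copies of $a$. A \emph{symmetry} is a self-adjoint unitary.

Let $p,q$ be projections over a unital \Cs{} $A$. Then $q\precsim p$ if and only if there is a matrix $T=pTq$ with $T^*T\ge\ep q$ for some $\ep>0$. The class $[p]-[q]\in K_0(A)$ is positive if and only if $q\oplus 1_N\precsim p\oplus 1_N$ for some $N$. A class which is non-positive at every stage of a unital inductive sequence is therefore non-positive in the limit.

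\begin{lemma}\label{lm:adjoin}
Let $A$ be unital, let $\xi\in K_0(A)$ be non-positive, and let $x\in A$. There is a unital \sh{} $\psi\colon A\to A_1$ such that $\psi_*(\xi)$ is non-positive and $\psi(x)=U|\psi(x)|$ for some unitary $U\in A_1$. If $x=x^*$, then $U$ can be taken to be a symmetry.
\end{lemma}

\begin{proof}
If $x$ is invertible, take $A_1=A$. If $x$ is invertible on one side only, its polar part is an isometry or a co-isometry, whose defect projection $e$ has class zero in $K_0(A)$. Let $A_1$ be the quotient by the ideal generated by $e$. If $q\precsim p$ over $A_1$, then $q\precsim p\oplus m\cdot e$ over $A$ for some $m$. Hence $\xi$ remains non-positive.

Suppose that $x$ has no inverse on either side. Let $A_1$ be the universal unital \Cs{} generated by $A$ and a unitary $U$ with $U|x|=x$, with the further relation $U=U^*$ if $x=x^*$. Assume that $\xi$ becomes positive. Then $\xi=[p]-[q]$, where $p,q$ are projections over $A$ and some matrix $T=pTq$ of polynomials in $A$, $U$, $U^*$ is bounded below on $q$.

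In a representation of $A_1$, the vector $T\omega$ is an $A$-linear combination of the entries of $\omega$ and of the results of finitely many operations, say $L$. Each operation applies $U$ or $U^*$ to an $A$-linear combination of the entries of $\omega$ and of earlier results. Attach two unknown vectors $\eta_j,\zeta_j$ to the $j$th operation. They stand for its input and its result if it applies $U$, and for its result and its input if it applies $U^*$. The expression for $T\omega$ and the $L$ equations prescribing the inputs make up a matrix
$$S=(p\oplus 1_L)\,S\,(q\oplus 1_{2L})$$
over $A$. In every representation of $A_1$, and for $\omega$ in the range of $q$,
\begin{equation}\label{eq:lin}
S(\omega,\eta,\zeta)=0\ \text{ and }\ \zeta=U\eta\quad\Longrightarrow\quad(\omega,\eta,\zeta)=0 .
\end{equation}

We write self-adjoint elements of the corner over $A$ defined by $q\oplus1_{2L}$ as quadratic forms in $(\omega,\eta,\zeta)$. Define a positive form $\Delta$ and a real vector space $\cG$ of forms as follows, with $\eta^\pm=\eta\pm\zeta$:
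$$\begin{array}{lll}
x\ne x^*:&\Delta=\big\|x\eta-|x^*|\zeta\big\|^2,&
\cG=\{\langle c\eta,\eta\rangle-\langle c\zeta,\zeta\rangle: c=c^*\in M_L(\C)\},\\[3pt]
x=x^*:&\Delta=\|x_-\eta^+\|^2+\|x_+\eta^-\|^2,&
\cG=\{\operatorname{Re}\langle c\eta^+,\eta^-\rangle: c\in M_L(\C)\}.
\end{array}$$
We claim that no state vanishes on both $S^*S+\Delta$ and $\cG$. Such a state would be given by a unit vector $(\omega,\eta,\zeta)$ in a representation of $A$ on a separable Hilbert space $H$. We extend the representation to $A_1$ so that $\zeta=U\eta$, contradicting \eqref{eq:lin}.

If $x\ne x^*$, first add representations of $A$ so that $\ker x$ and $\ker x^*$ both have dimension $\aleph_0$. Let $x=V|x|$ be the polar decomposition in $B(H)$. As $\Delta=0$, we have $VV^*\zeta_j=V\eta_j$. The components of the $\eta_j$ in $\ker x$ then have the same Gram matrix as the components of the $\zeta_j$ in $\ker x^*$. So $V$ extends to a unitary $U$ with $U\eta_j=\zeta_j$. If $x=x^*$, let $U$ be $1$ on the closed span of $x_+H$ and the vectors $\eta^+_j$, and $-1$ on its orthogonal complement. That complement contains $x_-H$ and the vectors $\eta_j^-$, so $U|x|=x$ and $U\eta=\zeta$. This proves the claim.

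By the Hahn--Banach theorem there are $K>0$ and $G\in\cG$ with
\begin{equation}\label{eq:HB}
K(S^*S+\Delta)+G\ \ge\ \|\omega\|^2+\|\eta\|^2+\|\zeta\|^2 .
\end{equation}
Let $c$ be the scalar matrix defining $G$, and let $\delta>0$. We substitute for $\eta,\zeta$ certain $A$-linear functions of a new variable $\nu\in H^L$. If $x\ne x^*$, put $x_\delta=x\max(|x|,\delta)^{-1}$, let $w$ be the support projection of $c_+$, and set
$$\eta=x_\delta^*w\nu+(1-w)\nu,\qquad \zeta=w\nu+x_\delta(1-w)\nu .$$
If $x=x^*$, write $c=w|c|$ with $w$ unitary. Take a continuous $\theta\colon\R\to[0,1]$ which is $0$ on $(-\infty,-\delta]$ and $1$ on $[\delta,\infty)$, and set
$$\eta^+=\theta(x)\nu,\qquad \eta^-=iw(1-\theta(x))\nu .$$
In both cases $G\le0$, $\Delta\le2\delta^2\|\nu\|^2$, and $\|\eta\|^2+\|\zeta\|^2\ge\frac14\|\nu\|^2$. Thus \eqref{eq:HB} gives
$$K\|S(\omega,\eta,\zeta)\|^2\ \ge\ \|\omega\|^2+(\tfrac14-2K\delta^2)\|\nu\|^2 .$$
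For small $\delta$ this shows that $q\oplus1_L\precsim p\oplus1_L$ over $A$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:hull}
Let $A$ be unital and let $\xi\in K_0(A)$ be non-positive. There is a unital \sh{} $\psi\colon A\to R$ such that $R$ has real rank zero and stable rank one, and $\psi_*(\xi)$ is non-positive.
\end{proposition}

\begin{proof}
If $x=U|x|$, then $x+\ep U$ is invertible for $\ep>0$, and it is self-adjoint if $x$ and $U$ are. Apply Lemma~\ref{lm:adjoin} repeatedly, enumerating so that a dense set of elements and a dense set of self-adjoint elements of each stage are eventually treated. Let $R$ be the inductive limit.
\end{proof}

We shall need a theorem of Kachkovskiy and Safarov \cite[Theorem~1.1]{KS}. If $z$ is an element of a unital \Cs{} $R$ of real rank zero, then its distance to the normal elements with finite spectrum is at most an absolute constant times
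$$\|z^*z-zz^*\|^{1/2}+\sup_{\lambda\in\C}\operatorname{dist}\big(z-\lambda,\mathrm{GL}_0(R)\big).$$
Here $\mathrm{GL}_0(R)$ is the component of $1$ in the group of invertibles. We write $O(\ep)$ for a quantity whose norm is at most an absolute constant times $\ep$, and we put $\Lambda=[-1,1]+i[-1,1]$.

\begin{lemma}\label{lm:normal}
Let $R$ be unital, of real rank zero and of stable rank one. Let $z=h+i\chi$, where $h,\chi\in R$ are self-adjoint contractions with $\|[h,\chi]\|\le\ep^2$. Suppose that $R$ is finite dimensional, or that for each $\lambda\in\Lambda$ there is a full projection $w\in R$ with $\|(z-\lambda)w\|\le5\ep$. Then $z=z'+O(\ep)$ for a normal element $z'\in R$ with finite spectrum.
\end{lemma}

\begin{proof}
It suffices to show that $\operatorname{dist}(z-\lambda,\mathrm{GL}_0(R))\le10\ep$ for all $\lambda$. This is clear if $R$ is finite dimensional. If $\lambda\notin\Lambda$, then the real or the imaginary part of $z-\lambda$ is definite, so $z-\lambda\in\mathrm{GL}_0(R)$.

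Otherwise take $w$ as in the statement and an invertible $a$ close to $z-\lambda$. The full corner $wRw$ has stable rank one and the same $K_1$-group as $R$. For algebras of stable rank one, $\mathrm{GL}/\mathrm{GL}_0\cong K_1$ by \cite[Theorem~2.10]{Rie}. Hence $a(u+1-w)\in\mathrm{GL}_0(R)$ for some unitary $u\in wRw$. This element is within $2\|aw\|$ of $a$.
\end{proof}

\section{Generators of bounded rank}

\begin{definition}
A \emph{system} over a \Cs{} $A$ is a triple $\Sigma=(E,s,y)$. Here $E\in A$ is a projection, and $s,y$ are polynomials in non-commuting variables $X_1,X_2$ with coefficients in $EAE$. We require $s$ to be a self-adjoint contraction whenever, in a representation of $A$, the variables are self-adjoint contractions on the range of $E$.

The \emph{length} $\ell$ of $\Sigma$ is twice the total number of occurrences of variables in the monomials of $E-s^2$, $y$ and $ys$. A \emph{solution} is a pair of self-adjoint contractions in $EAE$ at which
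$$s^2=E,\qquad y=0 .$$
A \sh{} $\psi\colon A\to R$ carries $\Sigma$ to a system $\psi(\Sigma)$ over $R$. If $A$ is unital and $\xi\in K_0(A)$, we call $\Sigma$ \emph{solvable relative to $\xi$} if there is a unital $\psi\colon A\to R$ such that $\psi(\Sigma)$ has a solution and $\psi_*(\xi)$ is non-positive.
\end{definition}

Fix a system $\Sigma$ over $A$ and natural numbers $r,n$. An \emph{admissible representation} is a representation of $A$ together with self-adjoint contractions $\kappa_1,\kappa_2$ supported on the range of $E$, such that $\kappa=\kappa_1^2+\kappa_2^2$ has rank at most $r$. Let $C$ be the \Cs{} generated by $A$ and $\kappa_1,\kappa_2$, normed by the supremum over all admissible representations. The hereditary subalgebra $\overline{\kappa C\kappa}$ has a separating family of representations of dimension at most $r$, so
\begin{equation}\label{eq:subhom}
\text{all irreducible representations of $\overline{\kappa C\kappa}$ have dimension at most $r$.}
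\end{equation}

Evaluate $s$ and $y$ at $(\kappa_1,\kappa_2)$, and put
$$d=\big((E-s^2)^2+y^*y+sy^*ys\big)^{1/2},\qquad \cL=\overline{Cd},\qquad N=\overline{dCd}+\C E+\C s .$$
Thus $\cL$ is the closed left ideal generated by $E-s^2$, $y$ and $ys$. Since $ys^2=y-y(E-s^2)$, we have $\cL s\subseteq\cL$. Therefore $N$ is a \Cs{} containing $\overline{dCd}=\cL\cap\cL^*$ as an ideal, and
$$A'=\big\{(a_{ij})_{i,j=0}^n\in M_{n+1}(C):\ a_{0j},\,a_{j0}^*\in\cL\text{ and }a_{ij}\in N\text{ for }i,j\ge1\big\}$$
is a \Cs. It is unital if $A$ is. It is generated by $A\otimes e_{00}$ and the \emph{standard generators}
\begin{equation}\label{eq:gen}
\kappa_1\otimes e_{00},\quad\kappa_2\otimes e_{00},\quad d\otimes e_{01},\quad s\otimes e_{11},\quad E\otimes e_{ij}\quad(1\le i,j\le n).
\end{equation}
The ideal $A'_0$ generated by the corner $C\otimes e_{00}$ consists of the matrices with $a_{ij}\in\overline{dCd}$ for $i,j\ge1$. It has finite codimension.

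The construction is functorial: a \sh{} $\varphi\colon A\to R$ induces $A'\to R'$, where $R'$ is formed from $\varphi(\Sigma)$, $r$ and $n$. A \sh{} $\pi\colon A\to M_n(\C)$ gives an embedding
$$\iota_\pi\colon A\to A',\qquad \iota_\pi(a)=a\otimes e_{00}+E\otimes\pi(a).$$
We shall use the following elements of $A'$:
\begin{equation}\label{eq:dil}
f=E\otimes e_{11},\qquad
\hat s=\begin{pmatrix}s&(E-s^2)^{1/2}\\ (E-s^2)^{1/2}&-s\end{pmatrix}.
\end{equation}
The second occupies rows and columns $0,1$, and $\hat s^2=E\otimes(e_{00}+e_{11})$.

\begin{lemma}\label{lm:typeI}
\begin{enumerate}
\item If $A$ is residually finite dimensional, then so is $A'$.
\item Let $A_1\subseteq A$ be a sub-\Cs{} containing $E$ and the coefficients of $\Sigma$. Let $\rho$ be a \sh{} on $A'$ such that $\rho(A_1\otimes e_{00})$ is of type~I. Then $\rho(A_1\otimes e_{00})$ and the images of the standard generators generate a type~I \Cs. In particular, $A'$ is of type~I if $A$ is.
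\end{enumerate}
\end{lemma}

\begin{proof}
(i). Let $(\sigma,\kappa_1,\kappa_2)$ be admissible. By \cite[Theorem~2.4]{EL}, $\sigma$ is a pointwise strong limit of representations $\sigma_\nu$ on the same space with finite dimensional essential subspaces. Together with the operators $\sigma_\nu(E)\kappa_i\sigma_\nu(E)$ these are admissible, and they converge strongly to the given triple. So $C$ is residually finite dimensional, and so is $A'\subseteq M_{n+1}(C)$.

(ii). Put $C_1=C^*(A_1,\kappa_1,\kappa_2)$. The ideal of $C_1$ generated by $\kappa$ is of type~I by \eqref{eq:subhom}. The quotient of $\rho(C_1\otimes e_{00})$ by the image of this ideal is a quotient of $\rho(A_1\otimes e_{00})$. Hence $\rho(C_1\otimes e_{00})$ is of type~I. Since $d,s\in C_1$, it is a hereditary subalgebra of the algebra in question, and it generates an ideal of finite codimension.
\end{proof}

The system $(E,X_1,0)$ will be called \emph{elementary}. It has length $4$ and the solution $(E,0)$.

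\begin{lemma}\label{lm:elementary}
Let $\Sigma$ be elementary, and suppose that $E$ is the sum of $r+1$ equivalent, mutually orthogonal projections $q_0,\dots,q_r\in A$. Then $q_0\otimes e_{00}\precsim(r+1)\cdot f$ in $A'$.
\end{lemma}

\begin{proof}
Choose $v_i\in A$ with $v_i^*v_i=q_0$ and $v_iv_i^*=q_i$. In an admissible representation, $\sum v_i^*\kappa_1^2v_i$ has trace, and hence norm, at most $r$. As $d=E-\kappa_1^2$, we get $\sum v_i^*dv_i\ge q_0$. Finally, $d^2\otimes e_{00}=(d\otimes e_{01})f(d\otimes e_{01})^*$.
\end{proof}

The next proposition is the central step. In it we map $K_0(A)$ to $K_0(A')$ by $a\mapsto a\otimes e_{00}$.

\begin{proposition}\label{prop:key}
Let $A$ be unital, and let $\Sigma$ be a system of length $\ell$ which is solvable relative to $\xi\in K_0(A)$. If $k\ge1$ and $r\ge k\ell$, then $\xi+j[f]$ is non-positive in $K_0(A')$ for every integer $j\le k$.
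\end{proposition}

\begin{proof}
It is enough to treat $j=k$. Assume that $\xi+k[f]=[e]$ for a projection $e$ over $A'$. The class $\xi$ vanishes in the finite dimensional quotient $A'/A_0'$, so $e$ is equivalent to $k\cdot f$ there. Lift the equivalence to a contraction $v=ev(k\cdot f)$. The entries of $k\cdot f-v^*v$ lie in $\overline{dCd}$, whence
$$k\cdot E\precsim e\oplus k\cdot d\quad\text{over }C .$$
Write $\xi=[p_0]-[q_0]$. Over $C$ we have $e\oplus q_0\oplus1_m\sim p_0\oplus k\cdot E\oplus1_m$ for some $m$. Put $p=p_0\oplus k\cdot E\oplus1_m$ and $q=q_0\oplus k\cdot E\oplus1_m$. Then $\xi=[p]-[q]$, and $q\precsim p\oplus k\cdot d$ over $C$. Hence there are matrices $T_1=pT_1q$ and $T_2=(k\cdot E)T_2q$ of polynomials in $A,\kappa_1,\kappa_2$ such that
\begin{equation}\label{eq:T}
T_1^*T_1+T_2^*(k\cdot d^2)T_2\ \ge\ q .
\end{equation}
We shall find an admissible representation in which \eqref{eq:T} fails.

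Choose $\psi\colon A\to R$ with $\psi_*(\xi)$ non-positive and a solution $(c_1,c_2)$ of $\psi(\Sigma)$. We suppress $\psi$. Let $\Omega$ be the state space of the corner over $R$ defined by $P=q\oplus k\cdot E$. For each $\phi\in\Omega$ fix a representation of $R$ on a space $H_\phi$ and a unit vector $(\omega,\eta)$ in the range of $P$ which implements $\phi$. Here $\eta=(\eta_1,\dots,\eta_k)$ with $\eta_j\in EH_\phi$.

For each occurrence of a variable in a monomial of $E-s^2$, $y$ or $ys$, take the part of the monomial to its right, both with and without that occurrence. Evaluating at $(c_1,c_2)$ gives elements $w_1,\dots,w_\ell\in ERE$. Let $G_\phi$ be the operator
$$G_\phi=\sum_{i=1}^{\ell}\sum_{j=1}^k\langle\,\cdot\,,w_i\eta_j\rangle\,w_i\eta_j$$
on $H_\phi$. It has rank at most $k\ell$, and $0\le G_\phi\le b$ where $b=1+\sum\|w_i\|^2$. Given $\delta>0$, choose $m'$ so that $t(1-t/b)^{2m'}\le\delta^2$ on $[0,b]$, and put
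$$Q_\phi=1-(1-G_\phi/b)^{m'},\qquad \kappa_i=Q_\phi c_iQ_\phi\quad(i=1,2).$$
This defines an admissible representation on $H_\phi$, and $\|(1-Q_\phi)w_i\eta_j\|\le\delta$ for all $i,j$. For every vector $\zeta$,
$$\|(\kappa_i-c_i)\zeta\|\le\|(1-Q_\phi)\zeta\|+\|(1-Q_\phi)c_i\zeta\| .$$
Apply each monomial to $\eta_j$, and replace the $c_i$ by the $\kappa_i$ one at a time, starting from the left. Since $(c_1,c_2)$ is a solution, we obtain
\begin{equation}\label{eq:small}
\|(k\cdot d)\eta\|\le K\delta ,
\end{equation}
with $K$ independent of $\phi$ and $\delta$.

Call a family of vectors in the spaces $H_\phi$ \emph{regular} if it has the form $\beta(\phi)(\omega,\eta)$, where $\beta(\phi)=\beta(\phi)P$ is a row over $R$ depending norm continuously on $\phi$. Inner products of regular families are continuous functions on $\Omega$. Regularity is therefore preserved by $G_\phi$, as well as by $R$, and hence by $\kappa_1$ and $\kappa_2$. It follows that
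$$(T_1\omega,\ T_2\omega-\eta)=S(\phi)(\omega,\eta)$$
for a norm continuous family of matrices $S(\phi)=(p\oplus k\cdot E)S(\phi)P$ over $R$.

As $\xi$ is non-positive over $R$, no $S(\phi)$ is bounded below on $P$. So the sets
$$Z(\phi)=\{\phi'\in\Omega:\ \phi'(S(\phi)^*S(\phi))=0\}$$
are non-empty and convex, and $Z$ has closed graph. By the fixed point theorem of Kakutani and Glicksberg \cite{Gli}, such a set-valued map on a compact convex set has a point with $\phi\in Z(\phi)$. At this point $T_1\omega=0$ and $T_2\omega=\eta$. Now \eqref{eq:T} and \eqref{eq:small} give $\|\omega\|\le K\delta$, and so
$$1=\|\omega\|^2+\|\eta\|^2\le(1+\|T_2\|^2)K^2\delta^2 .$$
The norm of $T_2$ is taken over $C$ and does not depend on $\delta$. For small $\delta$ we have a contradiction.
\end{proof}

\section{A stably finite example}

For $\ep>0$ put $\theta_\ep(t)=\max(-1,\min(1,t/\ep))$. Given a projection $E\in A$ and a self-adjoint $h\in EAE$, define a system
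$$\Sigma(h,\ep)=\big(E,\ \theta_\ep(h)+cX_1c,\ 0\big),\qquad c=(E-|\theta_\ep(h)|)^{1/2}.$$

\begin{lemma}\label{lm:rr}
\begin{enumerate}
\item $\Sigma(h,\ep)$ has a solution if $A$ is finite dimensional. If $A$ is unital, it is solvable relative to every non-positive class.
\item Let $\pi\colon A\to M_n(\C)$ be a \sh. Suppose that the first basis vector lies in the range of $\pi(E)$ and is an eigenvector of $\pi(h)$ with eigenvalue in $[-\ep,\ep]$. Then $\iota_\pi(h)$ is within $2\ep$ of an invertible self-adjoint element of $\iota_\pi(E)A'\iota_\pi(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). A symmetry $U\in EAE$ with $U|h|=h$ commutes with $h$ and satisfies $\theta_\ep(h)+cUc=U$, so it gives a solution. Such a symmetry exists if $A$ is finite dimensional. In general, apply Lemma~\ref{lm:adjoin} to $h+1-E$. The resulting symmetry fixes $1-E$, and its compression by $E$ will do.

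(ii). Put $h_1=h-\ep\theta_\ep(h)$. Then $ch_1=0$, so $s|h_1|=h_1$ and $(E-s^2)|h_1|=0$. Hence, in rows and columns $0,1$,
$$\diag(h_1,0)+\ep\hat s=\hat s\,\big(\diag(|h_1|,0)+\ep\big).$$
This element is self-adjoint and invertible in that corner, and it is within $2\ep$ of the corresponding block of $\iota_\pi(h)$. The complementary block of $\iota_\pi(h)$ is a scalar matrix, which an arbitrarily small perturbation makes invertible.
\end{proof}

\begin{lemma}\label{lm:full}
Let $A$ be unital, let $\xi\in K_0(A)$ be non-positive, and let $\pi\colon A\to M_n(\C)$ be a unital \sh. There are a unital embedding $\psi\colon A\to A_1$ and an embedding $\gamma\colon M_n(\C)\to A_1$ such that $\psi_*(\xi)$ is non-positive, $\gamma(e_{11})$ is full, and
$$\psi(a)\gamma(b)=\gamma(\pi(a)b),\qquad a\in A,\ b\in M_n(\C).$$
If $A$ is residually finite dimensional and of type~I, then so is $A_1$.
\end{lemma}

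\begin{proof}
Put $k=\max(1,\pi_*(\xi))$ and $r=4k$. Form $M_{r+1}(A)'$ from the elementary system with $E=1$. Set $\gamma(b)=1\otimes b$ and
$$\psi(a)=\diag(a,0,\dots,0)\otimes e_{00}+\gamma(\pi(a)),$$
and let $A_1$ be the corner defined by $\psi(1)$. The class $\psi_*(\xi)=\xi+\pi_*(\xi)[f]$ is non-positive by Proposition~\ref{prop:key}. The projection $f=\gamma(e_{11})$ is full by Lemma~\ref{lm:elementary}. The last claim follows from Lemma~\ref{lm:typeI}.
\end{proof}

\begin{theorem}\label{thm:finite}
There is a unital, separable, simple, stably finite \Cs{} $A$ of real rank zero which is an inductive limit of type~I \Cs s, and for which $K_0(A)$ is not weakly unperforated.
\end{theorem}

\begin{proof}
Start with $C(S^2\times S^2)$ and $\xi=[q_1]+[q_2]-[1]$, where $q_1,q_2$ are the Bott projections of the two factors. This class has rank one and non-zero second Chern class, so it is non-positive. Since $1\precsim 2\cdot q_i$ by \cite[Lemma~3.1]{Ror}, the class $2\xi$ is represented by a non-zero projection.

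We build a sequence of unital embeddings of residually finite dimensional type~I \Cs s, keeping $\xi$ non-positive, by steps of two kinds. Given $a\ne0$, choose $\pi$ with $\pi(a)\neq0$; then Lemma~\ref{lm:full} makes $a$ full. Given a non-invertible self-adjoint $h$ and $\ep>0$, choose a unital $\pi$ for which $\pi(h)$ has an eigenvalue in $[-\ep,\ep]$. Use $\iota_\pi$ for the system $\Sigma(h,\ep)$, with $E=1$ and $r$ large. By Lemmas~\ref{lm:typeI} and~\ref{lm:rr} and Proposition~\ref{prop:key}, this step is permitted, and it brings $h$ within $2\ep$ of a self-adjoint invertible.

Arrange that $a=(x^*x-\frac12)_+$ and $h=x+x^*$ are eventually treated, for all rational $\ep>0$ and all $x$ in a dense subset of each stage. Every non-zero ideal of the limit contains a non-zero element $a$ of this form, so the limit is simple. It has real rank zero and is stably finite. In its $K_0$-group, $2\xi>0$ while $\xi$ is not positive.
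\end{proof}

\section{A shift invariant construction}

We now perform the construction of Section~3 at a doubly infinite, periodic sequence of times. The steps at integer times create projections $g_j$ and $p_j$, whose sums will be the infinite and the finite projection. Further steps will be inserted between them, so we describe the construction by generators and relations.

A \emph{scheme} has a set of \emph{times} $\cT\subseteq\R$, which is a disjoint union of finitely many cosets $\cT_0=\Z,\cT_1,\dots,\cT_m$ of $\Z$. To each $t\in\cT$ belong natural numbers $r_t,n_t$ and the \emph{symbols of time $t$},
\begin{equation}\label{eq:symbols}
\kappa_1^t,\quad\kappa_2^t,\quad v^t,\quad w^t,\quad e^t_{ij}\quad(1\le i,j\le n_t).
\end{equation}
Let $\cF$ be the universal \Cs{} generated by all symbols as contractions, subject only to the relations that the families $(e^t_{ij})$, $t\in\Z$, are mutually orthogonal systems of matrix units. For $t\in\R$, let $\cF_t$ and $\cF_{<t}$ be generated by the symbols of times $\le t$ and $<t$. These subalgebras are retracts of $\cF$, so they have the corresponding universal property. Put
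$$g_j=\sum_i e^j_{ii},\qquad p_j=e^j_{11},\qquad j\in\Z .$$
A \emph{window} is a sum of finitely many consecutive $g_j$.

To each $t\in\cT$ belong, moreover, a system $\Sigma_t$ over $\cF_{<t}$, whose projection $E_t$ is a window, and a \sh{} $\pi_t\colon\cF_{<t}\to M_{n_t}(\C)$. All data are invariant under the shift $t\mapsto t+1$. The shift thus induces an automorphism $\alpha$ of $\cF$ with $\Sigma_{t+1}=\alpha(\Sigma_t)$ and $\pi_{t+1}\circ\alpha=\pi_t$.

Given a \sh{} $\varphi\colon\cF_{<t}\to A$, form $A'$ from $\varphi(\Sigma_t)$, $r_t$ and $n_t$. Define $\varphi'\colon\cF_t\to A'$ by sending the symbols \eqref{eq:symbols} to the standard generators \eqref{eq:gen}, and by
$$\varphi'(x)=\varphi(x)\otimes e_{00}+\varphi(E_t)\otimes\pi_t(x),\qquad x\in\cF_{<t}.$$
For $\varphi=\mathrm{id}$ this map is onto $(\cF_{<t})'$; let $I_t$ be its kernel. By functoriality, every $\varphi'$ vanishes on $I_t$.

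A \emph{model} of $\cF_t$ (or of $\cF_{<t}$) is a finite dimensional representation, possibly degenerate, which vanishes on all but finitely many symbols and on $I_{t'}$ for all times $t'\le t$ (respectively $t'<t$). The first two requirements on a scheme are these.
\begin{itemize}
\item[(S1)] For $t\in\Z$, the system $\Sigma_t$ is elementary with $E_t=g_{t-1}$, and $r_t=4$, $n_t=50$, $\pi_t=0$.
\item[(S2)] For $t\in\cT_i$ with $i\ge1$, the coefficients of $\Sigma_t$ lie in the \Cs{} generated by finitely many symbols of times $<t$ in $\cT_0\cup\dots\cup\cT_{i-1}$. The representation $\pi_t$ is a model with $\sum_j\pi_t(g_j)=1$. The number $r_t$ is at least $n_t$ times the length of $\Sigma_t$.
\end{itemize}

Models restrict to models. Conversely, let $\sigma$ be a model of $\cF_{<t}$. Evaluating $\sigma'$ at $\kappa_1=\kappa_2=0$ gives a model of $\cF_t$ whose restriction contains $\sigma$. The supremum over models therefore defines an $\alpha$-invariant $C^*$-seminorm on $\bigcup_t\cF_t$. Let $D$ be the Hausdorff completion, and let $D_t$ and $D_{<t}$ be the images of $\cF_t$ and $\cF_{<t}$. The last requirement is the following.
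\begin{itemize}
\item[(S3)] Let $t\in\cT\setminus\Z$. Suppose that $A$ is unital, that $\varphi\colon\cF_{<t}\to A$ factors through $D_{<t}$, and that $\pi_t$ is the composition of $\varphi$ with a unital representation of $A$. Then $\varphi(\Sigma_t)$ is solvable relative to every non-positive class in $K_0(A)$.
\end{itemize}
Taking $\cT=\Z$ gives a first scheme.

\begin{proposition}\label{prop:scheme}
For every scheme the following hold.
\begin{enumerate}
\item The image in $D$ of each symbol is supported in a window, so the windows form an approximate unit for $D$.
\item $2\cdot g_{j-1}\precsim g_j$ in $D_j$.
\item $D$ is an inductive limit of type~I \Cs s.
\item $g_0\not\precsim\sum_{|j|\le N}p_j$ in $D$, for every $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use that $D_t$ is a quotient of $(\cF_{<t})'$ for $t\in\cT$.

(i). The standard generators are supported under $E_t\otimes1_{n_t+1}$. This projection equals $g_{t-1}+g_t$ if $t\in\Z$. Otherwise it lies under any window $E\ge E_t$ in $\cF_{<t}$ with $\pi_t(E)=1$.

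(ii). The projection $g_{j-1}$ is the sum of five projections equivalent to $10\cdot p_{j-1}$. Lemma~\ref{lm:elementary} gives $10\cdot p_{j-1}\precsim5\cdot p_j$. Multiply by $10$.

(iii). By (S2), each finite set of times lies in a finite set $\mathcal S$ which, along with any non-integer $t$, contains the times of the symbols needed for the coefficients of $\Sigma_t$. Let $G_t\subseteq D_t$ be generated by the matrix units of integer times $\le t$ and the symbols of times $\le t$ in $\mathcal S$. Define $G_{<t}$ likewise. It suffices to show that each $G_t$ is of type~I.

This is clear for $t<\min\mathcal S$, and we proceed by induction along $\cT$. At a time $t\notin\mathcal S$, the algebra gains at most a direct summand $M_{50}(\C)$. At a time $t\in\mathcal S$, the image in $D$ of $x\otimes e_{00}$, for $x\in\cF_{<t}$, is $x(1-\sum_ie^t_{ii})$. The elements of this form with $x\in G_{<t}$ constitute a quotient of $G_{<t}$, so Lemma~\ref{lm:typeI}~(ii) applies.

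(iv). For each time $t\ge0$ we construct a unital, residually finite dimensional $A_t$ and a \sh{} $\varphi_t\colon\cF_t\to A_t$. It will vanish on all but finitely many symbols and on $I_{t'}$ for $t'\le t$, and the class
$$\xi(\varphi_t)=\sum_{j\le t}[\varphi_t(p_j)]-[\varphi_t(g_0)]$$
will be non-positive. Finite dimensional representations of $A_t$ then give models, so $\varphi_t$ factors through $D_t$. This proves (iv), since a subequivalence of projections in $D$ already holds in some $D_t$.

Let $A_0=M_{50}(\C)$. Let $\varphi_0$ send $e^0_{ij}$ to $e_{ij}$, $w^0$ to $e_{11}$, and all other symbols to $0$. Then $\xi(\varphi_0)=-49$. To see that $\varphi_0(I_0)=0$, take an admissible representation for $\Sigma_0$ in which $\kappa_1$ is the projection onto a unit vector $\zeta$. Then $d\zeta=0$ and $s\zeta=\zeta$. The span of the copies of $\zeta$ in coordinates $1,\dots,50$ is invariant under $(\cF_{<0})'$, and it carries $\varphi_0$.

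Let $t>0$, and let $\varphi\colon\cF_{<t}\to A$ be the map from the preceding time. If $t\in\Z$, take $\varphi_t=\varphi'$. Then $\xi(\varphi_t)=\xi(\varphi)+[f]$, which is non-positive by Proposition~\ref{prop:key} with $k=1$. If $t\notin\Z$, first replace $\varphi$ by $\varphi\oplus\pi_t$, with values in $A\oplus M_{n_t}(\C)$. This preserves the properties above and makes (S3) applicable. Again take $\varphi_t=\varphi'$. Now $\xi(\varphi_t)=\xi(\varphi)+j[f]$ for an integer $j\le n_t$, and Proposition~\ref{prop:key} applies with $k=n_t$. In both cases $A_t=A'$ is residually finite dimensional by Lemma~\ref{lm:typeI}, and the vanishing conditions hold because $\pi_t$ is a model.
\end{proof}

Next we insert a new coset of times. Let $\Sigma=(E,s,y)$ be a system over $\cF$, where $E$ is a window and the coefficients lie in the \Cs{} generated by finitely many symbols. Call $\tau\in\R\setminus\cT$ \emph{late} for $\Sigma$ if $E$ and these symbols belong to $\cF_\tau$, and $\pi_t(E)=0$ for all times $t>\tau$. Up to shifts there are only finitely many $\pi_t$, each vanishing on all but finitely many $g_j$. So all sufficiently large $\tau\notin\cT$ are late.

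\begin{lemma}\label{lm:insert}
Let $\tau$ be late for $\Sigma$, and let $\pi\colon\cF_\tau\to M_n(\C)$ be a model with $\sum_j\pi(g_j)=1$. Suppose that
\begin{itemize}
\item[{\rm(a)}] $\pi(\alpha^{l}(\Sigma))$ has a solution in $\pi(\cF_{\tau+l})$ for each integer $l<0$;
\item[{\rm(b)}] the statement in {\rm(S3)} holds with $\tau,\Sigma,\pi$ in place of $t,\Sigma_t,\pi_t$.
\end{itemize}
Then the scheme can be enlarged to a scheme with times $\cT\cup(\tau+\Z)$ and algebra $\tilde D$, such that the inclusion of symbols induces an equivariant \sh{} $D\to\tilde D$. Moreover, the map $\cF_\tau\to\tilde D$ factors as
$$\cF_\tau\xrightarrow{\ \iota_\pi\ }(\cF_\tau)'\xrightarrow{\ \rho\ }\tilde D ,$$
where $(\cF_\tau)'$ is formed from $\Sigma$, $n$ and some $r$.
\end{lemma}

\begin{proof}
We mark the objects of the new scheme by a tilde. At time $\tau+l$ use the system $\alpha^l(\Sigma)$, the number $n$, and a fixed $r\ge n$ large enough for (S2). For old times $t$, let $\tilde\pi_t$ extend $\pi_t$ by zero on the new symbols.

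For $l<0$, lift the solution in (a) to self-adjoint contractions $c^l_1,c^l_2$ in $\alpha^l(E)\cF_{\tau+l}\alpha^l(E)$. For $l\ge0$ put $c_i^l=0$. Let $\beta\colon\tilde\cF\to\cF$ fix the old symbols, send $\kappa_i^{\tau+l}$ to $c_i^l$, and send the other new symbols to $0$. Define $\tilde\pi_\tau=\pi\circ\beta$, and define $\tilde\pi_{\tau+l}$ by shifting. All these representations vanish on all but finitely many symbols. We check that they are models.

Let $t$ be an old time. Since $\tau$ is late, $\tilde\pi_t=\pi_t\circ\beta$. Functoriality, applied to $\beta$ and to the inclusion $\cF\subseteq\tilde\cF$, gives
$$\beta(\tilde I_t)\subseteq I_t\subseteq\tilde I_t .$$
Thus, for an old model $\sigma$, the representation $\sigma\circ\beta$ vanishes on the ideals $\tilde I_t$ of old times in its domain.

Let $t=\tau+l$ be a new time in the domain of $\sigma\circ\beta$. Suppose that $\sigma(c^l_1),\sigma(c_2^l)$ form a solution and that $\sigma(\alpha^l(E))$ has rank at most $r$. Together with $\sigma\circ\beta|_{\tilde\cF_{<t}}$ they form an admissible representation in which $d=0$. Applied to the $(0,0)$ entry, it gives a representation of $(\tilde\cF_{<t})'$ which agrees with $\sigma\circ\beta$ on all symbols. So $\sigma\circ\beta$ vanishes on $\tilde I_t$. This applies to $\sigma=\pi$ by the choice of the $c_i^l$. It also applies to each old $\pi_{t'}$ with $t'>t$, because $\pi_{t'}(\alpha^l(E))=0$. Hence (S1) and (S2) hold.

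Since $I_t\subseteq\tilde I_t$, new models restrict to old models. This gives the map $D\to\tilde D$. It also shows that a map $\varphi$ as in (S3) for the new scheme restricts to one for the old scheme, or to one as in (b). So (S3) holds. Finally, let $\rho$ be the composition $(\cF_\tau)'\to(\tilde\cF_{<\tau})'\to\tilde D$.
\end{proof}

\section{An example with a finite and an infinite projection}

The next three lemmas each start from a scheme and enlarge it, if necessary, by Lemma~\ref{lm:insert}. We use the same letter for an element and its images. By Proposition~\ref{prop:scheme}~(i), a model satisfies $\sum_j\pi(g_j)=1$ once its null space is discarded, and we always do this.

\begin{lemma}\label{lm:ideal}
Let $a$ be a non-zero element of $\bigcup_tD_t$. After an enlargement, the ideal of $\tilde D$ generated by $a$ contains $g_j$ for all sufficiently negative $j$.
\end{lemma}

\begin{proof}
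Choose $\tau\notin\cT$ with $a\in D_\tau$, and a model $\pi$ of $\cF_\tau$ with $\pi(a)\ne0$. Take the elementary system with $E=g_i$, where $i$ is so negative that $\tau$ is late and $\pi(g_j)=0$ for $j\le i$. Conditions (a) and (b) are trivial.

Let $Q$ be the quotient of the image of $\rho$ by the ideal that $a$ generates there. Since $\pi(a)\neq0$, the elements $E\otimes e_{kl}$ vanish in $Q$. Hence so does $d\otimes e_{00}$, and $g_i=\kappa_1^2\otimes e_{00}$ in $Q$. By \eqref{eq:subhom}, the irreducible representations of $g_iQg_i$ have dimension at most $r$. As $2^m\cdot g_{i-m}\precsim g_i$, we get $g_{i-m}=0$ in $Q$ whenever $2^m>r$.
\end{proof}

\begin{lemma}\label{lm:window}
Let $E$ be a window, let $h=EhE$ be a self-adjoint $^*$-polynomial in the symbols, and let $\ep>0$. After an enlargement, $h$ is within $2\ep$ of an invertible self-adjoint element of $E\tilde DE$.
\end{lemma}

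\begin{proof}
We may assume that $h$ is not invertible in $EDE$. Let $\tau$ be late for $\Sigma(h,\ep)$. The models of $\cF_\tau$ determine the norm of $D_\tau$, so for one of them, $\pi$, the operator $\pi(h)$ has an eigenvalue in $[-\ep,\ep]$ on the range of $\pi(E)$. Now combine Lemmas~\ref{lm:rr} and~\ref{lm:insert}.
\end{proof}

For $x\in D$ supported in a window and $m\ge1$, put
$$\langle x\rangle_m=\sum_{l\in\Z}\alpha^{lm}(x)\in\mathcal M(D),$$
the sum being strictly convergent. We call such multipliers \emph{periodic}. They form a unital $^*$-algebra, and our example will be its closure. Lemma~\ref{lm:window} does not reach these elements, since they are not supported in a window. The next lemma cuts them into blocks which are.

\begin{lemma}\label{lm:cut}
Let $h=\langle x\rangle_m$, where $x$ is a self-adjoint $^*$-polynomial in the symbols, and let $0<\ep<\frac12$. Suppose that $\|h\|\le1$ and that each point of $[-1,1]$ is within $\ep$ of the spectrum of $h$. After an enlargement, there are a self-adjoint periodic $h_2=h+O(\ep)$, a periodic $V$ with periodic inverse, an integer $m'$, and a projection $Q\in\tilde D$ supported in a window, such that
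$$\langle Q\rangle_{m'}=1,\qquad V^*h_2V=\langle x'\rangle_{m'}\quad\text{for some }x'\in Q\tilde DQ .$$
\end{lemma}

\begin{proof}
\emph{The window.} Choose $b\ge1$ with $g_ihg_j=0$ for $|i-j|>b$. For a large integer $L$ put
$$E_0=\sum_{|j|\le L}g_j,\quad E=\sum_{|j|\le L+b}g_j,\quad E_\pm=\sum_{L-b<\pm j\le L}g_j,\quad\chi=\sum_{|j|\le L}\frac jL\,g_j,$$
and $z=E_0hE_0+i\chi$. We take $L$ so large that $b(b+1)/L\le\ep^2$. Then $\|[E_0hE_0,\chi]\|\le\ep^2$ and $\|(\chi\mp1)E_\pm\|\le\ep^2$.

Fix a finite subset of the spectrum of $h$ which is $2\ep$-dense in $[-1,1]$. For each $\mu$ in this set there is $c\in D$ of norm one, supported in a window, with $\|(h-\mu)c\|<\ep$. The translates $\alpha^{lm}(c)$ have the same property. If $L$ is large, it follows that for every $\lambda\in\Lambda$ one of these translates satisfies
\begin{equation}\label{eq:approx}
c=E_0c,\qquad\|(z-\lambda)c\|\le4\ep .
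\end{equation}

\emph{The system.} Lift $EhE$ to a self-adjoint $^*$-polynomial in $E\cF E$. Define $\Sigma=(E,s,y)$ by
$$s=E_0X_1E_0+\sum_{L<|j|\le L+b}\sgn(j)\,g_j,\qquad h'=EhE-K\ep X_2,\qquad y=[s,h'],$$
where $K$ is an absolute constant determined below. Let $\tau$ be late for $\Sigma$.

Consider a \sh{} $D_\tau\to R$ such that Lemma~\ref{lm:normal} applies to $z$ in $E_0RE_0$. We show that $\Sigma$ has a solution in $R$. Let $z'$ be the normal element from that lemma. Take for $X_1$ the symmetry $c_1=\sgn(\operatorname{Im}z')$ of $E_0RE_0$, with $\sgn(0)=1$. Then $s^2=E$. As $c_1$ commutes with $z'$, we have $[c_1,E_0hE_0]=O(\ep)$. As $|\sgn(t)\mp1|\le2|t\mp1|$, we have $(c_1\mp1)E_\pm=O(\ep)$. Only $E_+$ and $E_-$ are linked by $h$ to the outside of $E_0$, so $[s,EhE]=O(\ep)$. For a suitable absolute $K$, the element
$$c_2=(2K\ep)^{-1}(EhE-sEhEs)$$
is thus a self-adjoint contraction, and $(c_1,c_2)$ is a solution.

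\emph{The model.} By \eqref{eq:approx} and compactness of $\Lambda$, there is a model $\pi_1$ of $\cF_\tau$ with the following property: for each $\lambda\in\Lambda$, some unit vector $\zeta$ in the range of $\pi_1(E_0)$ has $\|(\pi_1(z)-\lambda)\zeta\|\le5\ep$. Let $\pi$ be the direct sum of five copies of $\pi_1$.

Condition (a) of Lemma~\ref{lm:insert} follows from the finite dimensional case of Lemma~\ref{lm:normal}. For (b), let $\varphi\colon\cF_\tau\to A$ be as in (S3), and let $\xi\in K_0(A)$ be non-positive. Apply Lemma~\ref{lm:full} and then Proposition~\ref{prop:hull} to obtain $A\to R$ with $\xi$ still non-positive. For $\zeta$ as above, the image $w\in R$ of $\gamma(\zeta\zeta^*)$ is a full projection under $E_0$ with $\|(z-\lambda)w\|\le5\ep$. So Lemma~\ref{lm:normal} applies in $E_0RE_0$, and (b) holds. Enlarge the scheme.

\emph{One cut.} Construct a solution in $\pi_1$ as above, and let $s_\pi,h'_\pi$ be the resulting values of $s,h'$ in $\pi$. Taking $\lambda=0$, we see that $z'$ has a unit eigenvector $\zeta$ in the range of $\pi_1(E_0)$ with eigenvalue $O(\ep)$. It is an eigenvector of $s$. The vectors $E_0hE_0\zeta$ and $\chi\zeta$ are $O(\ep)$, hence so are $E_\pm\zeta$ and $h'\zeta$. We may assume that the five copies of $\zeta$ were chosen as the first five basis vectors of $\C^n$. With $W=e_{11}+\dots+e_{55}$ and $\hat s$ as in \eqref{eq:dil}, define in $(\cF_\tau)'$
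$$\tilde h=h'\otimes e_{00}+E\otimes(1-W)h'_\pi(1-W),\qquad \tilde s=\hat s+E\otimes s_\pi(1-e_{11}).$$
Then $\tilde h=\iota_\pi(EhE)+O(\ep)$. The element $\tilde s$ is a symmetry in the corner defined by $\iota_\pi(E)$, and it acts as $\sgn(j)$ on $\iota_\pi(g_j)$ for $L<|j|\le L+b$.

Put $Y=\frac12(\tilde h-\tilde s\tilde h\tilde s)=\frac12\tilde s[\tilde s,\tilde h]$. With $u=(E-s^2)^{1/2}$ we have
$$[\tilde s,\tilde h]=\begin{pmatrix}y&-h'u\\ uh'&0\end{pmatrix}$$
in rows and columns $0,1$. All entries lie in $\cL$; for $uh'$ this follows from $(E-s^2)h'=h'(E-s^2)-sy-ys$. As $Y$ is self-adjoint, it belongs to $M_2(\overline{dCd})$. We can therefore define $a\in(\cF_\tau)'$ by placing $Y_+^{1/2}$ in rows $2,3$ and $Y_-^{1/2}$ in rows $4,5$, both in columns $0,1$. Put $J=E\otimes(e_{22}+e_{33}-e_{44}-e_{55})$. Then
\begin{equation}\label{eq:rel}
a^*Ja=Y,\qquad J^2a=a,\qquad aJ=0,\qquad \tilde hJ=0 .
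\end{equation}
Moreover, $J$ is supported under $\iota_\pi(E_0)$, and both $J$ and $\tilde h-Y$ commute with $\tilde s$. Map all these elements to $E\tilde DE$ by $\rho$.

\emph{Periodic cuts.} Let $m'>2(L+2b)$ be a multiple of $m$, and write $\bar c=\langle c\rangle_{m'}$ for $c\in E\tilde DE$. This defines a \sh{} on $E\tilde DE$. Let $h_1=h+\langle\tilde h-EhE\rangle_{m'}$. Since $(h-EhE)E_0=0$, we have $h_1\bar J=0$. For $\delta>0$ put
$$h_2=h_1+\delta(\bar a+\bar a^*)+\delta^2\bar J,\qquad V=1-\delta^{-1}\bar J\bar a .$$
Then $V^{-1}=1+\delta^{-1}\bar J\bar a$, and $h_2=h+O(\ep)$ for small $\delta$. From \eqref{eq:rel} we get
$$h_2V=h_1-\bar Y+\delta\bar a^*+\delta^2\bar J,\qquad V^*h_2V=h_1-\bar Y+\delta^2\bar J .$$
The last element commutes with the projection $P=\frac12(E+\tilde s)+\sum_{j>L+b}g_j$. Indeed, its compression to $E$ commutes with $\tilde s$, and each of its remaining entries links two $g_j$ which both have $j>L$ or both have $j<-L$. By periodicity it commutes with all the projections $\alpha^{lm'}(P)$, which decrease with $l$. Take $Q=P-\alpha^{m'}(P)$.
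\end{proof}

\begin{theorem}\label{thm:main}
There is a unital, separable \Cs{} $B$ such that:
\begin{enumerate}
\item $B$ is nuclear and belongs to the UCT class;
\item $B$ is simple;
\item $B$ has real rank zero;
\item the unit of $B$ is infinite, and $B$ contains a non-zero finite projection.
\end{enumerate}
\end{theorem}

\begin{proof}
Starting from the scheme with $\cT=\Z$, make a sequence of enlargements, with algebras $D^{(1)}\to D^{(2)}\to\cdots$. Let $x$ range over the $^*$-polynomials with coefficients in $\mathbb Q+i\mathbb Q$ in the symbols of these schemes, $E$ over the windows, $m$ over the natural numbers, and $\ep$ over the positive rationals. By a diagonal enumeration, arrange that each of the following is attempted at infinitely many stages, and carried out whenever its hypotheses hold:
\begin{itemize}
\item Lemma~\ref{lm:ideal} for $(x^*x-\frac12)_+$;
\item Lemma~\ref{lm:window} for $E(x+x^*)E$ and $\ep$;
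\item Lemma~\ref{lm:cut} for $\langle x+x^*\rangle_m$ and $\ep$.
\end{itemize}
From now on $(D,\alpha)$ denotes the inductive limit. By Proposition~\ref{prop:scheme}, $D$ is nuclear and in the UCT class, the windows form an approximate unit, and
\begin{equation}\label{eq:final}
2\cdot g_0\precsim g_1,\qquad g_0\not\precsim\sum_{|j|\le N}p_j\quad\text{for all }N .
\end{equation}
Every non-zero ideal of $D$ contains a non-zero element $(x^*x-\frac12)_+$, and hence contains $g_j$ for all sufficiently negative $j$. For every window $E$, the corner $EDE$ has real rank zero.

Let $B\subseteq\mathcal M(D)$ be the norm closure of the periodic elements.

(i). Let $B_m$ be the closure of the elements $\langle x\rangle_m$, so that $B$ is the closure of the increasing union of the $B_{m!}$. Put $F=g_1+\dots+g_m$, and represent $D$ faithfully and non-degenerately on $H$. In the regular representation of $D\rtimes_{\alpha^m}\Z$, the range of $F$ is $\bigoplus_l\alpha^{-lm}(F)H$, which we identify with $H$. If $u$ is the implementing unitary and $x\in FD\alpha^{lm}(F)$, then $xu^l$ acts on this space as $\langle x\rangle_m$. Hence
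\begin{equation}\label{eq:corner}
B_m\cong F(D\rtimes_{\alpha^m}\Z)F .
\end{equation}
This corner is full, so each $B_m$ is separable, nuclear and in the UCT class. The same then holds for $B$.

(ii). Let $b$ be a positive element of norm one in an ideal $I$ of $B$. Choose a positive periodic $b_0$ with $\|b-b_0\|<\frac14$, and a window $E$ with $\|Eb_0E\|>\frac12$. If $m$ is a large multiple of the period of $b_0$, then $\langle E\rangle_mb_0\langle E\rangle_m=\langle Eb_0E\rangle_m$. Hence $I$ contains $\langle a\rangle_m$, where $a=(Eb_0E-\frac14)_+\ne0$. The ideal of $D$ generated by $a$ contains a sum $F$ of $m$ consecutive $g_j$. Write $F=\sum_ix_i^*ax_i$ with finitely many $x_i\in EDF$. The projections $\alpha^{lm}(E)$ are mutually orthogonal, so
$$1=\langle F\rangle_m=\sum_i\langle x_i\rangle_m^*\langle a\rangle_m\langle x_i\rangle_m\in I .$$

(iii). First let $h\in B$ be self-adjoint with spectrum $[-1,1]$, and let $\ep\in(0,\frac12)$ be rational. Choose $h_0=\langle x+x^*\rangle_m$ from our list with $\|h-h_0\|<\ep$ and $\|h_0\|<1$. The isomorphism \eqref{eq:corner} also holds at each stage, and crossed products commute with inductive limits. So $h_0$ is a contraction at all sufficiently late stages. Its spectrum there contains its spectrum in $B$. Lemma~\ref{lm:cut} has therefore been applied to $h_0$ and $\ep$.

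In the notation of that lemma, $QDQ$ has real rank zero, and $c\mapsto\langle c\rangle_{m'}$ is a unital \sh{} $QDQ\to B$. So $V^*h_2V$ is a limit of self-adjoint invertibles of $B$, and hence so is $h_2=h+O(\ep)$. As $\ep$ was arbitrary, $h$ is such a limit too.

Now let $h\in B$ be any self-adjoint element, and let $\ep>0$. If the spectrum of $h$ omits a point $\lambda\in[-\ep,\ep]$, then $h-\lambda$ is invertible. Otherwise $\theta_\ep(h)$ has spectrum $[-1,1]$, and so it is the limit of self-adjoint invertibles $k_n$. Put $u_n=\sgn(k_n)$ and $h_1=h-\ep\theta_\ep(h)$. Then $u_n\theta_\ep(h)\to|\theta_\ep(h)|$ and $h_1=\theta_\ep(h)|h_1|$, whence
$$u_n(h_1+\ep u_n)\longrightarrow|h_1|+\ep .$$
For large $n$, the self-adjoint element $h_1+\ep u_n$ is therefore invertible, and it is within $2\ep$ of $h$.

(iv). By \eqref{eq:final} there are $v_1,v_2\in g_1Dg_0$ with $v_i^*v_j=\delta_{ij}g_0$, and $g_0\neq 0$. Then $\langle v_1\rangle_1$ and $\langle v_2\rangle_1$ are isometries with orthogonal ranges, so the unit is infinite.

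Put $p=\langle p_0\rangle_1=\sum_jp_j$. It is non-zero, since $50\cdot p\sim1$. Suppose that $p$ is infinite. An infinite projection in a simple \Cs{} is properly infinite and dominates every projection (see \cite[Section~2]{Ror}). So there is an isometry $v=pv$ in $B$. Since $vg_0\in D$, some window $E$ satisfies $\|(1-E)vg_0\|<1$. Then $Epvg_0$ is bounded below on $g_0$, and $g_0\precsim Ep$. This contradicts \eqref{eq:final}.
\end{proof}

\section{Applications of the main results}

Real rank zero allows us to prescribe the matrix size at which finiteness is lost.

\begin{corollary}\label{cor:n}
For every $n\ge1$ there is a unital, separable, simple, nuclear \Cs{} $A$ of real rank zero, in the UCT class, such that $M_n(A)$ is finite and $M_{n+1}(A)$ is infinite.
\end{corollary}

\begin{proof}
Let $p$ be a non-zero finite projection in the algebra $B$ of Theorem~\ref{thm:main}. Since $B$ is simple, non-elementary and of real rank zero, there are non-zero projections $q,e$ with $n\cdot q\precsim p$ and $n\cdot e\precsim q$. Put $q_j=q\oplus j\cdot e$. Then $n\cdot q_0$ is finite, while $q_j$ is infinite for large $j$. Let $j$ be maximal with $n\cdot q_j$ finite. As $n\cdot q_{j+1}\precsim(n+1)\cdot q_j$, the corner over $B$ defined by $q_j$ has the required properties.
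\end{proof}

The counterexample to Elliott's classification conjecture in \cite[Section~7]{Ror} can now be given within the class of algebras of real rank zero.

\begin{corollary}
There are two non-isomorphic unital, separable, simple, nuclear \Cs s of real rank zero, in the UCT class, with the same Elliott invariant. A unital, separable, simple, nuclear, infinite dimensional \Cs{} of real rank zero need not be $\mathcal Z$-stable, even if it is stably finite.
\end{corollary}

\begin{proof}
Let $B$ be as in Theorem~\ref{thm:main}. The algebra $B\otimes\mathcal O_\infty$ is purely infinite and simple, hence of real rank zero \cite{BP}, and it is not isomorphic to $B$. The two algebras have the same $K$-theory and class of the unit. Both are traceless with $K_0^+=K_0$.

A simple unital $\mathcal Z$-stable \Cs{} is stably finite or purely infinite, and its $K_0$-group is weakly unperforated \cite{GJS}. So neither $B$ nor the algebra of Theorem~\ref{thm:finite} is $\mathcal Z$-stable.
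\end{proof}

A ring is \emph{separative} if $2a=a+b=2b$ implies $a=b$ in its monoid of finitely generated projective modules. Ara, Goodearl, O'Meara and Pardo \cite{AGOP} asked whether all exchange rings are separative. They also showed that a unital \Cs{} is an exchange ring precisely when it has real rank zero.

\begin{corollary}
There is a simple unital exchange ring which is not separative.
\end{corollary}

\begin{proof}
Take $A$ from Corollary~\ref{cor:n} with $n=1$. By \cite[Section~1]{Cun}, each class in $K_0(A)$ is represented by an infinite projection over $A$, which is unique up to equivalence. Let $q$ be an infinite projection with $[q]=[1]$. Then $1\oplus1$, $1\oplus q$ and $q\oplus q$ are infinite and have the same class, so they are equivalent. But $1$ is finite, and hence not equivalent to $q$.
\end{proof}

The building blocks in Theorem~\ref{thm:finite} are of type~I, but we have no bound on the dimensions of their irreducible representations. We have also not determined the stable rank of the limit. This leaves the following question open.

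\begin{question}
Can a simple nuclear \Cs{} of real rank zero whose $K_0$-group is not weakly unperforated have stable rank one? Can it be an AH-algebra?
\end{question}

\end{document}
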